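\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{thmA}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\K}{\mathbb K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\e}{\varepsilon}
\newcommand{\vs}{\varsigma}
\newcommand{\sfp}{\mathsf p}
\newcommand{\sfd}{\mathsf d}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title[Einstein metrics on projective spaces]{Affine weights and the Einstein geometry of complex and quaternionic projective spaces}
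\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for all sufficiently large $n$, each of $\C P^n$ and $\HH P^n$ carries at least $n/5$ pairwise non-homothetic inhomogeneous Einstein metrics. In particular, the canonical metric is not the only Einstein metric on $\HH P^n$, or on $\C P^n$ with $n$ even, once $n$ is large. The metrics have cohomogeneity one. Their principal orbits are fibred by small $3$-spheres whose squared radius is approximately an affine function on the orbit space. The slope of this function is selected by an explicit cubic polynomial, which plays the part of a weighted Futaki invariant. We also compute the volumes asymptotically, and deduce that the number of connected components of the Einstein moduli space of $\C P^n$, and of $\HH P^n$, tends to infinity with $n$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

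\subsection{Motivation and Background}
An old problem in Riemannian geometry asks whether the canonical metric of a compact rank one symmetric space is, up to homothety, its only Einstein metric; see \cite{besse,ziller}. Deformation theory does not help to find others, since the canonical metrics are isolated \cite{koiso}.

For spheres there is a large supply of further examples. It includes the homogeneous metrics of Jensen \cite{jensen} and Bourguignon--Karcher \cite{bk}, the Sasaki--Einstein metrics of Boyer--Galicki--Koll\'ar \cite{bgk}, and the cohomogeneity one metrics of \cite{bohm,nw,wang}.

Much less is known for projective spaces. Ziller \cite{ziller} classified their homogeneous Einstein metrics: there is a second one on $\C P^n$ for odd $n\ge3$, and none other than the canonical one on $\HH P^n$, $n\ge 2$, or on $\C P^n$ for even $n$. Cohomogeneity one Einstein metrics on $\C P^n$ were studied in \cite{agg}, and inhomogeneous examples were recently found by Cao-Labora and Rodr\'iguez-V\'azquez \cite{cr}. To the best of our knowledge, the inhomogeneous examples available so far occupy finitely many dimensions, and no non-canonical Einstein metric has been published on any $\HH P^n$ with $n\ge2$.

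\smallskip
Our approach has parallels with the work of Apostolov, Maschler and T{\o}nnesen-Friedman \cite{amt} on the admissible bundles $P(E_0\oplus E_\infty)$ of \cite{acgt}. They describe a metric by a profile on the momentum interval, and rescale it conformally by means of a positive affine function, the weight. Prescribing the scalar curvature of the new metric leads to a linear boundary value problem. This has one solvability condition, the vanishing of a weighted Futaki invariant, which is an explicit function of the weight. In \cite[Sect.~4.1]{amt} a zero is found by comparing signs at the two extreme weights, namely those which vanish at an end of the interval.

Following them, we describe a metric by profiles on an interval, but we study the full Einstein equation on projective spaces of the form $P(\HH^p\oplus\C^q)$ and $P(\HH^p\oplus\HH^q)$. Here the analogue of the affine weight is the squared radius of a small $3$-sphere. The equations are no longer linear, but their nonlinear terms are small in large dimension. The solvability condition becomes, to leading order, a cubic equation for the slope of the weight, and the cubic has opposite signs at the two extreme weights.

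Several other ingredients are borrowed. Small $3$-sphere fibres over $\HH P^{p-1}$ go back to Jensen \cite{jensen}, and were used in cohomogeneity one by Page--Pope \cite{pp}, B\"ohm \cite{bohm} and Chi \cite{chi}. Our parametrization of the fibre metrics is that of Cheeger deformations \cite{cheeger}. The use of the inverse dimension as a small parameter in the Einstein equation is familiar in general relativity \cite{est}.

\subsection{Main Results}
Let $\K$ be $\C$ or $\HH$, and put $k=\dim_\R\K-1$. Consider the projective space of right $\K$-lines
\[
M=P_\K(\HH^p\oplus\K^q),\qquad d_1=4p,\quad d_2=(k+1)q .
\]
Thus $M=\C P^{2p+q-1}$ or $M=\HH P^{p+q-1}$. The basic existence statement is the following.

\begin{thmA}\label{A}
(see Theorems~\ref{existence} and~\ref{inhomogeneous} below) Fix $\eta\in(0,\frac12)$. If
\begin{equation}\label{range}
\eta\le \frac{d_1}{d_1+d_2}\le1-\eta
\end{equation}
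and $d_1+d_2$ is large enough in terms of $\eta$, then $M$ admits an inhomogeneous Einstein metric $h_{p,q}$ of positive scalar curvature. The identity component of its isometry group acts with cohomogeneity one, with singular orbits of codimensions $d_1$ and $d_2$.
\end{thmA}

Different splittings of the same vector space give different metrics, and we obtain

\begin{thmA}\label{B}
(see Theorem~\ref{counting}) There is $n_0$ such that for every $n\ge n_0$, each of $\C P^n$ and $\HH P^n$ admits at least $n/5$ pairwise non-homothetic inhomogeneous Einstein metrics.
\end{thmA}

For a metric with $\Ric(h)=\lambda h$, $\lambda>0$, put $\cV(h)=\lambda^{\frac12\dim M}\Vol(M,h)$, where $\dim$ is the real dimension. This is a homothety invariant.

\begin{thmA}\label{C}
(see Theorems~\ref{volume} and~\ref{counting}) As $\dim M\to\infty$, uniformly under \eqref{range},
\[
\frac{\cV(h_{p,q})}{\cV(g_{\rm can})}\sim e^3\Big(\frac2{\dim M}\Big)^{\frac32}\Big(\frac{d_1+d_2}{d_1}\Big)^{\frac32}\Big(\frac{d_1+d_2}{d_2}\Big)^{\frac k2}.
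\]
Consequently, the number of connected components of the moduli space of unit volume Einstein metrics on $\K P^n$ tends to infinity with $n$.
\end{thmA}

We have not estimated $n_0$, and the method says nothing in low dimensions, in particular for $\C P^2$ and $\HH P^2$.

\subsection{Structure of the paper}
Section~\ref{s:setup} reduces the Einstein equation to a system on an interval (Proposition~\ref{reduction}), introduces the cubic, and estimates the nonlinear terms (Proposition~\ref{sources}). The theorems are proved in Section~\ref{s:proofs}. Section~\ref{s:examples} looks at two special cases. The linear estimates are proved in Appendix~\ref{s:linear}.

\section{Adapted metrics on projective spaces}\label{s:setup}

\subsection{The manifolds}
Assume $p,q\ge3$. Let $G$ be $Sp(p)\times U(q)$ if $\K=\C$, and $Sp(p)\times Sp(q)$ if $\K=\HH$. It acts on $M$ with finite kernel, and its orbits are the level sets of
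\[
x([v_1:v_2])=\frac{|v_1|^2}{|v_1|^2+|v_2|^2}\in[0,1].
\]
The orbits $x=0$ and $x=1$ have codimensions $d_1$ and $d_2$. Their complement is $M_0=(0,1)\times P$, where
\[
P=(S^{d_1-1}\times S^{d_2-1})/\Gamma
\]
and $\Gamma$ is the group of unit elements of $\K$.

The manifold $P$ is an $S^3$-bundle over $\HH P^{p-1}\times\K P^{q-1}$. Let $g_1,g_2$ be the metrics on the two factors for which the Hopf maps from the unit spheres are Riemannian submersions. Their dimensions and Einstein constants are
\[
m_1=d_1-4,\quad m_2=d_2-k-1,\qquad \mu_1=m_1+8,\quad \mu_2=m_2+3k-1 .
\]
We put $N=\dim P=m_1+m_2+3$. On $S^{d_1-1}\times S^{d_2-1}$, write
\[
v_1^*dv_1-v_2^*dv_2=\sigma_1\mathbf i+\sigma_2\mathbf j+\sigma_3\mathbf k .
\]
The tensor $\sigma_1^2+\sigma_2^2+\sigma_3^2$ descends to $P$, and so does $\sigma_1^2$ when $\K=\C$. Set $\tau_1=1$, and $\tau_2=0$ or $1$ according as $\K=\C$ or $\HH$. Thus $\tau_1+2\tau_2=k$.

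Throughout, a prime denotes $d/dx$, and
\[
\chi=x(1-x),\qquad \zeta=1-2x,\qquad D=\chi\,\frac d{dx}.
\]

\subsection{Adapted metrics}
Given positive functions $A=e^E$, $C_1$, $C_2$ on $(0,1)$, with $C_1=C_2$ if $\K=\HH$, the associated \emph{adapted metric} on $M_0$ is
\begin{equation}\label{g}
\begin{gathered}
g=\frac{dx^2}{4\chi A}+x\,g_1+(1-x)\,g_2+\Theta_1\sigma_1^2+\Theta_2(\sigma_2^2+\sigma_3^2),\\
\frac1{\Theta_j}=\frac1{C_j}+\frac1x+\frac{\tau_j}{1-x}.
\end{gathered}
\end{equation}
The canonical metric $g_{\rm can}$ corresponds to $A=1$ and $C_j=\infty$, that is, to $\Theta_j^{\rm can}=x(1-x)^{\tau_j}$. We shall use the quantities
\begin{equation}\label{abc}
\begin{gathered}
\alpha_j=\frac{\Theta_j}x,\quad \beta_j=\frac{\tau_j\Theta_j}{1-x},\quad \gamma_j=\frac{\Theta_j}{C_j},\qquad \alpha_j+\beta_j+\gamma_j=1,\\
t_1=8-2\alpha_1-4\alpha_2,\qquad t_2=3k-1-2\beta_1-4\beta_2,\\
\rho_1=2(\Theta_1/\Theta_2)^2,\qquad \rho_2=4-2\Theta_1/\Theta_2,\qquad \theta_j=D\log\Theta_j .
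\end{gathered}
\end{equation}

\begin{lemma}\label{orbit}
The Ricci tensor of a principal orbit is diagonal with respect to \eqref{g}. Its eigenvalues on the summands with coefficients $x$, $1-x$ and $\Theta_j$ are, respectively,
\[
\frac{m_1+t_1}x,\qquad \frac{m_2+t_2}{1-x},\qquad \frac{\rho_j+m_1\alpha_j^2+m_2\beta_j^2}{\Theta_j}.
\]
Moreover, $\Ric(g)(\partial_x,X)=0$ for all $X$ tangent to the orbit.
\end{lemma}

\begin{proof}
Replace $x$ and $1-x$ by arbitrary constants $B_1,B_2>0$. The map $P\to\HH P^{p-1}\times\K P^{q-1}$ is a Riemannian submersion whose fibres are totally geodesic Berger spheres. O'Neill's formula \cite[Ch.~9]{besse} gives the scalar curvature
\[
\frac{m_1\mu_1}{B_1}+\frac{m_2\mu_2}{B_2}+\frac8{\Theta_2}-\frac{2\Theta_1}{\Theta_2^2}
-\frac{m_1(\Theta_1+2\Theta_2)}{B_1^2}-\frac{m_2(\Theta_1+2\tau_2\Theta_2)}{B_2^2}.
\]
The isotropy summands are irreducible and pairwise inequivalent (for $\K=\HH$ the last two form a single summand). Hence the Ricci eigenvalue on a summand of dimension $m$ and coefficient $B$ is obtained by applying $-\frac Bm\partial_B$ to this expression.

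The form $\Ric(g)(\partial_x,\cdot)$ on $P$ is $G$-invariant. It therefore vanishes if $\K=\HH$, and is a multiple of $\sigma_1$ if $\K=\C$. In the latter case the isometry $[v_1:v_2]\mapsto[v_1\mathbf j:\bar v_2]$ reverses $\sigma_1$, so the multiple is zero.
\end{proof}

\begin{lemma}\label{extension}
Let $u=u(x)$, and suppose that $h=e^{2u}g$ is Einstein on $M_0$. Suppose that at both ends of $(0,1)$ the functions $E$, $D^iE$, $D^iu$ and $D^i\log C_j$, $i=1,2$, are $O(\chi^{3/4})$. Then $h$ extends to a $G$-invariant Einstein metric on $M$, which is smooth for a smooth structure diffeomorphic to the standard one.
\end{lemma}

\begin{proof}
The functions $u$ and $\log C_j$ have finite limits at each end. Near one end, let $\bar h$ be obtained by replacing them by these limits, and $A$ by $1$. The tensors $(\Theta_1^{\rm can})^2\sigma_1^2$ and $(\Theta_2^{\rm can})^2(\sigma_2^2+\sigma_3^2)$ extend smoothly to $M$ (for $\K=\HH$, take their sum). Since
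\[
\Theta_j-\Theta_j^{\rm can}=-\frac{(\Theta_j^{\rm can})^2}{C_j+\Theta_j^{\rm can}},
\]
$\bar h$ is a smooth metric near the singular orbit.

Let $r\asymp\chi^{1/2}$ be the distance to that orbit. Each block $T$ of $g_{\rm can}$ in \eqref{g} satisfies $|\nabla^iT|=O(r^{-i})$. The hypotheses thus give $|\nabla^i(h-\bar h)|=O(r^{3/2-i})$ for $i\le2$. So $h$ extends to a metric of class $C^{1,1/2}$.

Such a metric admits harmonic coordinates of class $C^{2,1/2}$ near every point \cite{dk}. In them, the Einstein equation on $M_0$ reads $\partial_a(h^{ab}\partial_bh_{ij})=q_{ij}(h,\partial h)$, with $q_{ij}$ smooth. As $h$ is $C^1$ and the singular orbits have codimension at least two, this equation holds weakly across them. By Schauder theory, $h$ is smooth in harmonic coordinates. These coordinates form a smooth atlas which is $C^2$-compatible with the standard one, and $C^1$-diffeomorphic smooth manifolds are diffeomorphic.
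\end{proof}

\subsection{Conformally Einstein adapted metrics}
The conformal factor can be eliminated from the Einstein equation. Define
\begin{equation}\label{coeffs}
\begin{gathered}
b_0=(1-x)(m_1+t_1)-x(m_2+t_2),\qquad b=2b_0+4\zeta A,\\
\Lambda=m_1+m_2+t_1+t_2+2A,\qquad \Delta v=4\chi A\,v''+b\,v',\\
\mathsf m=m_1(1-x)^2+m_2x^2,
\end{gathered}
\end{equation}
and
\begin{align}
J={}&(e^{-E}-1)b_0+(1-x)t_1-xt_2+\zeta-DE-\theta_1-2\theta_2,\label{J}\\
\cR={}&\theta_1^2+2\theta_2^2-(\zeta-DE)^2-2\chi-\frac{J^2}{N-1}\label{R}\\
&-e^{-E}\big[(1-x)^2t_1+x^2t_2-2(1-x)Dt_1+2xDt_2\big],\notag\\
S_j={}&2\rho_j-2\alpha_j^2t_1-2\beta_j^2t_2+\frac{4A\Theta_j}\chi\,\Xi_j,\label{S}
\end{align}
where
\[
\Xi_j=\gamma_j\alpha_j(1-x-D\log C_j)^2+\gamma_j\beta_j(x+D\log C_j)^2+\alpha_j\beta_j .
\]

\begin{prop}\label{reduction}
Suppose that
\begin{gather}
\Delta\log C_j+2\Lambda=\frac{S_j}{\gamma_j^2C_j},\qquad j=1,2,\label{I}\\
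2D^2E+e^{-E}b_0\,DE-(1-e^{-E})\,\mathsf m=\cR,\label{II}
\end{gather}
and let $u$ satisfy $2(N-1)Du=J$. Then $h=e^{2u}g$ is Einstein on $M_0$, and its Einstein constant $\lambda$ satisfies
\begin{equation}\label{lambda}
\lambda e^{2u}=\Lambda-\Delta u .
\end{equation}
\end{prop}

\begin{proof}
Let $r$ be arclength for $g$ normal to the orbits, with a dot denoting $\partial_r$. Let $L$ be the shape operator of the orbits, and put $H=\tr L+(N-1)\dot u$. Then
\[
\Ric(h)=\Ric(g)-(N-1)(\nabla du-du\otimes du)-(\ddot u+H\dot u)\,g .
\]
By the Gauss and Riccati equations \cite{ew} and Lemma~\ref{orbit}, the first two terms add up to $\Lambda g$ if and only if
\begin{gather}
(\partial_r^2+H\partial_r)\log B=2\mathsf r_B-2\Lambda,\qquad B\in\{x,1-x,\Theta_1,\Theta_2\},\label{tangential}\\
-\dot H=\Lambda+\tr L^2-(N-1)\dot u^2.\label{normal}
\end{gather}
Here $\mathsf r_B$ is the eigenvalue given by Lemma~\ref{orbit}.

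We have $\partial_r=2\sqrt{A/\chi}\,D$, and the eigenvalues of $L$ are $\sqrt{A/\chi}\,D\log B$. The choice of $u$ means that
\[
H=\sqrt{A/\chi}\;\mathsf H,\qquad \mathsf H=e^{-E}b_0+\zeta-DE .
\]
Hence $\partial_r^2+H\partial_r=\Delta$. For $B=x$ and $B=1-x$, equation \eqref{tangential} now holds by the definitions of $b$ and $\Lambda$.

Differentiating the formula for $1/\Theta_j$ twice gives
\[
\Delta\log\Theta_j=\gamma_j\Delta\log C_j+\alpha_j\Delta\log x+\beta_j\Delta\log(1-x)-\frac{4A}\chi\,\Xi_j .
\]
Substitute this into \eqref{tangential} for $B=\Theta_j$, use the two cases already established, and multiply by $\Theta_j=\gamma_jC_j$. The terms in $m_1$ and $m_2$ cancel, and what remains is \eqref{I}.

Finally, \eqref{normal} multiplied by $\chi/A$ reads
\[
-2D\mathsf H+(\zeta-DE)\mathsf H=e^{-E}\chi\Lambda+\mathsf m+\theta_1^2+2\theta_2^2-\frac{J^2}{N-1}.
\]
This is \eqref{II}, in view of $D\zeta=-2\chi$ and the identity
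\[
\zeta b_0-2Db_0-\chi(\Lambda-2A)=\mathsf m+(1-x)^2t_1+x^2t_2-2(1-x)Dt_1+2xDt_2 .
\]
Thus $\Ric(h)=(\Lambda-\Delta u)g$, and Schur's lemma finishes the proof.
\end{proof}

\subsection{Affine weights and the obstruction polynomial}
From now on we assume \eqref{range}, and put
\[
\e=\frac1{2\mu_1+2\mu_2+8},\qquad x_0=\e(2\mu_1+4),\qquad \xi=x-x_0,\qquad R=\e^{-1/10}.
\]
We always take $\e$ small in terms of $\eta$. As $x_0=d_1/(d_1+d_2)+O(\e)$, we may assume $x_0\in[\frac\eta2,1-\frac\eta2]$. Unless stated otherwise, the constants implicit in $O(\cdot)$, $\lesssim$ and $\asymp$ depend only on $\eta$.

The model for $\e\Delta$ is the Jacobi operator
\begin{equation}\label{jacobi}
\cL v=4\e\chi v''-\xi v'=\frac{(4\e\chi\sfp\,v')'}{\sfp},\qquad \chi\cL=4\e D^2-(\xi+4\e\zeta)D .
\end{equation}
Here $\sfp$ is the probability density on $(0,1)$ proportional to $x^{\mu_1/2}(1-x)^{\mu_2/2}$. We write $\av f=\int_0^1f\sfp\,dx$, and note that $\av\xi=0$.

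Let $s$ be the coordinate with $D=\partial_s$ and $s(x_0)=0$. Then
\[
\min(|s|,1)\lesssim|\xi|\le|s|,\qquad \chi^{-1}\lesssim e^{|s|},\qquad \partial_s\log(\chi\sfp)=-\frac{\xi}{4\e}.
\]
So the density $\chi\sfp$ of $\sfp\,dx$ in the variable $s$ is $\asymp\e^{-1/2}$ for $|s|\le\sqrt\e$. Everywhere it is $\lesssim\e^{-1/2}\exp(-a\min(s^2,|s|)/\e)$, for some $a=a(\eta)>0$. Hence, for any fixed $i,B\ge0$,
\begin{equation}\label{moments}
\av{|s|^ie^{BR|s|}}\lesssim\e^{i/2},\qquad \av{\xi^2}\asymp\e ,
\end{equation}
where the first constant also depends on $i$ and $B$.

We shall look for solutions with $C_j\approx4\e c_y$, where $c_y$ is the \emph{affine weight}
\[
c_y=1+y\xi,\qquad -\frac1{1-x_0}<y<\frac1{x_0}.
\]
The stated range of $y$ is the one for which $c_y>0$ on $[0,1]$. All these weights solve the limiting equation $(\cL+1)c=1$, because $(\cL+1)\xi=0$. The first correction to this equation will be $\e Q_y$, with
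\[
Q_y(x)=\frac{4\chi y^2}{c_y}+4c_y+8c_y\Big(\frac1x+\frac{k}{3(1-x)}\Big).
\]
It can be absorbed only if it is orthogonal to $\xi$. In view of \eqref{moments}, this leads to the polynomial
\begin{equation}\label{F}
\cF(y):=Q_y'(x_0)=4y\,c_y(0)c_y(1)-\frac{8\,c_y(0)}{x_0^2}+\frac{8k\,c_y(1)}{3(1-x_0)^2}.
\end{equation}

\begin{lemma}\label{root}
The cubic $\cF$ has exactly one root $y_*$ in $(-\frac1{1-x_0},\frac1{x_0})$, and this root is simple. There is $\delta=\delta(\eta)\in(0,1)$ such that $y_+=\frac{1-\delta}{x_0}$ and $y_-=-\frac{1-\delta}{1-x_0}$ satisfy $\pm\cF(y_\pm)\ge\delta$. For $y\in[y_-,y_+]$ we have $c_y\ge\delta$ on $[0,1]$.
\end{lemma}

\begin{proof}
At $y=1/x_0$ we have $c_y(0)=0$, so $\cF>0$. At $y=-1/(1-x_0)$ we have $c_y(1)=0$, so $\cF<0$. The leading coefficient of $\cF$ is negative. Hence there is one root in the interval and one on each side of it. The existence of $\delta$ follows from the compactness of the range of $x_0$.
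\end{proof}

\subsection{The nonlinear terms}
We use the weights
\[
\psi=\min\big(1,(\chi/\e)^{3/4}\big),\qquad w=\frac{\e\psi}\chi=\min\big(\e/\chi,(\e/\chi)^{1/4}\big).
\]
Note that $\chi\le\psi$ and $\e\le w$. Let $\cK$ be the set of $(y,\varphi,\vs,E)\in[y_-,y_+]\times C^1(0,1)^3$ such that
\begin{equation}\label{K}
|\varphi|,|\vs|\le R\e,\qquad |E|,|D\varphi|\le R\e\psi,\qquad |DE|,|D\vs|\le R\sqrt\e\,\psi ,
\end{equation}
and $\vs=0$ if $\K=\HH$. An element of $\cK$ defines an adapted metric by
\[
c=c_y+\varphi,\qquad C_1=4\e c\,e^{2\vs},\qquad C_2=4\e c\,e^{-\vs}.
\]
Thus $c\asymp1$, $C_j\asymp\e$ and $D\log C_j=O(\psi)$. We set
\[
\Sigma_j=\frac{4\e c\,S_j}{\gamma_j^2C_j},\qquad \kappa_j=C_j\Big(\frac1x+\frac{\tau_j}{1-x}\Big).
\]

\begin{lemma}\label{terms}
The following hold on $\cK$.
\begin{enumerate}
\item[(i)] Where $\chi\ge\e$, up to errors $O(\vs^2+w^2)$,
\[
\Sigma_1=4+16\vs+8\kappa_2,\qquad \Sigma_2=4-8\vs+4\kappa_1+4\kappa_2 .
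\]
\item[(ii)] Where $\chi\le\e$, we have $\Sigma_j=O(w)$.
\item[(iii)] Everywhere, $D\alpha_j$, $D\beta_j$ and $\cR$ are $O(\psi)$, and $J=O(R\psi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Here $\gamma_j=(1+\kappa_j)^{-1}$, and $\kappa_j,\alpha_j,\beta_j,\Theta_j/\chi,\Xi_j$ are all $O(w)$. So $S_j=2\rho_j+O(w^2)$. Since $\Theta_1/\Theta_2=e^{3\vs}\gamma_1/\gamma_2$, we get, up to $O(w^2)$,
\[
\Sigma_1=4e^{4\vs}\gamma_2^{-2},\qquad \Sigma_2=e^{\vs}\gamma_2^{-2}\big(8-4e^{3\vs}\gamma_1/\gamma_2\big).
\]
The claim is the Taylor expansion of these expressions.

(ii) Put $z=\chi/\e\le1$, so that $z\le\psi$ and $w=\psi/z\ge1$.

Near $x=0$ we have $\alpha_j\asymp1$, $\gamma_j\asymp z$, and $e_j:=1-\alpha_j=\beta_j+\gamma_j=O(z)$. Also
\[
\frac{A\Theta_j}\chi=1+O(\psi),\qquad \Xi_j=e_j+O(z\psi),\qquad \frac{\Theta_1}{\Theta_2}=1-e_1+e_2+O(z^2),
\]
and $t_1=2+2e_1+4e_2$. Hence, up to $O(z\psi)$,
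\begin{align*}
S_1&=(4-8e_1+8e_2)-(4-4e_1+8e_2)+4e_1=0,\\
S_2&=(4+4e_1-4e_2)-(4+4e_1)+4e_2=0 .
\end{align*}
So $\Sigma_j=O(z\psi/z^2)=O(w)$. If $\K=\HH$, the end $x=1$ is symmetric.

Let $\K=\C$ and $x$ be near $1$. Then $\gamma_1\asymp z$, and $e:=1-\beta_1=\alpha_1+\gamma_1$ and $\Theta_1/\Theta_2$ are $O(z)$. Moreover $t_2=2e$, $A\Theta_1/\chi=1+O(\psi)$ and $\Xi_1=e+O(z\psi)$. So $S_1=-4e+4e+O(z\psi)$, and $\Sigma_1=O(w)$. On the other hand $\gamma_2\asymp1$, $\beta_2=0$, $\Theta_2/\chi=O(1/z)$ and $\Xi_2=O(\psi^2)$. So $\Sigma_2=O(w)$ as well.

(iii) We have
\begin{equation}\label{theta}
\begin{gathered}
\theta_j=\gamma_jD\log C_j+(1-x)\alpha_j-x\beta_j,\\
D\alpha_j=\alpha_j(\theta_j-1+x),\qquad D\beta_j=\beta_j(\theta_j+x).
\end{gathered}
\end{equation}
Thus $t_j,Dt_j,\theta_j$ are bounded. Also $(e^{-E}-1)b_0=O(R\psi)$ and $R^2/N\le1$. This settles the region $\chi\ge\e$, where $\psi=1$.

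Where $\chi\le\e$, the description in (ii) and \eqref{theta} give, up to $O(\psi)$,
\[
(t_1,\theta_1,\theta_2)=(2,1,1)\ \text{ near }0,\qquad (t_2,\theta_1,\theta_2)=(2\tau_2,-1,-\tau_2)\ \text{ near }1 .
\]
They also give $D\alpha_j,D\beta_j=O(\psi)$. On inserting these values, the constant terms in \eqref{J} and \eqref{R} cancel.
\end{proof}

Put $V=\xi^2+x_0(1-x_0)$. From \eqref{coeffs} we have
\begin{equation}\label{lower}
\begin{gathered}
\e b=-\xi+\e b_1,\qquad 2\e\Lambda=1-4\e+\e\Lambda_1,\\
2\e b_0=-\xi+O(\e),\qquad 2\e\mathsf m=V+O(\e),
\end{gathered}
\end{equation}
where $b_1$ and $\Lambda_1$ are linear combinations of $A-1$, $\alpha_j$, $\beta_j$ with bounded coefficients. In particular, $b_1$ and $\Lambda_1$ are both $O(1)$ and $O(Rw)$.

Take the mean of the equations \eqref{I} with weights $\frac13,\frac23$, and also their difference. The system \eqref{I}--\eqref{II} then becomes
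\begin{equation}\label{system}
(\cL+1)\varphi=f_0,\qquad \Big(\cL-\frac2c\Big)\vs=f_1,\qquad \Big(\cL-\frac V\chi\Big)E=f_2,
\end{equation}
where
\begin{align*}
f_0={}&\frac{4\e\chi (c')^2}c+\Big(1-\frac1A\Big)(\varphi-\xi\varphi')\\
&+\frac1A\Big[\frac{\Sigma_1+2\Sigma_2}{12}-1+\e(4-\Lambda_1)c-\e b_1c'\Big],\\
f_1={}&\frac{\Sigma_1-\Sigma_2}{12cA}-\frac{2\vs}c-\Big(\xi+\frac{\e b}A\Big)\vs',\\
\chi f_2={}&2\e\cR-\big(\xi+4\e\zeta+2\e e^{-E}b_0\big)DE+2\e(1-e^{-E})\mathsf m-VE .
\end{align*}
The $f_i$ involve at most first derivatives of the unknowns. If $\K=\HH$, then $f_1=0$.

\begin{prop}\label{sources}
On $\cK$ we have $f_0,f_1,f_2=O(w)$. The number $\omega=\av{\xi f_0}/\av{\xi^2}$ satisfies
\begin{equation}\label{omega}
\omega/\e=\cF(y)+O(\e^{3/10}),
\end{equation}
and
\begin{equation}\label{remainder}
f_0-\e Q_y(x_0)-\omega\xi=O\big(w(|\xi|+\sqrt\e)\big).
\end{equation}
\end{prop}

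\begin{proof}
By \eqref{K}, $|\varphi'|\le Rw$ and $|\vs'|\le R\e^{-1/2}w$. Also $\chi w\le\e$. By \eqref{lower}, the coefficient of $\vs'$ in $f_1$ and that of $DE$ in $\chi f_2$ are $O(R\e)$. The last two terms of $\chi f_2$ add up to $O(R^2\e^2\psi)$. Since $R^2\sqrt\e\le1$, Lemma~\ref{terms} gives $f_i=O(w)$.

On the interval $|\xi|\le\eta/4$ we have $w\asymp\e$, and Lemma~\ref{terms}(i) gives
\[
\frac{\Sigma_1+2\Sigma_2}{12}-1=\frac23(\kappa_1+2\kappa_2)+O(R^2\e^2)=8\e c_y\Big(\frac1x+\frac k{3(1-x)}\Big)+O(R^2\e^2).
\]
Hence $f_0=\e Q_y+O(\e^{9/5})$ there. Using Taylor's formula on this interval, and $f_0=O(w)$ outside it, we obtain on all of $(0,1)$
\[
f_0=\e Q_y(x_0)+\e\cF(y)\xi+O\big(w(\xi^2+\e^{4/5})\big).
\]
Now multiply by $\xi$ and average, using $w\le\e/\chi$ and \eqref{moments}. This gives \eqref{omega}, and \eqref{remainder} follows.
\end{proof}

\section{Proof of the main results}\label{s:proofs}

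\subsection{Existence of Einstein metrics}

\begin{thm}\label{existence}
Assume \eqref{range}. If $\e$ is small enough, the system \eqref{system} has a solution in $\cK$, and $y=y_*+O(\e^{3/10})$. The corresponding metric $h_{p,q}=e^{2u}g$ extends to an Einstein metric on $M$.
\end{thm}

\begin{proof}
We define a map $\Psi:(y,\varphi,\vs,E)\mapsto(\tilde y,\tilde\varphi,\tilde\vs,\tilde E)$ on $\cK$, with $c$, $f_i$ and $\omega$ computed from the argument.
\begin{itemize}
\item $\tilde y$ is the point of $[y_-,y_+]$ nearest to $y-\omega/\e$.
\item $\tilde\varphi=\e Q_y(x_0)+v$, where $v$ is the solution of
\[
(\cL+1)v=f_0-\e Q_y(x_0)-\omega\xi
\]
given by Lemma~\ref{resonant}. That lemma applies by \eqref{remainder} and the definition of $\omega$.
\item $\tilde\vs$ and $\tilde E$ are the bounded solutions of
\[
(\cL-2/c)\tilde\vs=f_1,\qquad (\cL-V/\chi)\tilde E=f_2
\]
given by Lemma~\ref{coercive}.
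\end{itemize}
By Proposition~\ref{sources} and these two lemmas, the new functions satisfy \eqref{K} with $O(\e^{-1/20})$ in place of $R=\e^{-1/10}$. If $\K=\HH$, then $\tilde\vs=0$. Therefore $\Psi(\cK)\subset\cK$ for small $\e$.

Fix such an $\e$, and give $C^1(0,1)$ the topology of $C^1$-convergence on compact subsets. Then $\cK$ is a closed convex subset of a Fr\'echet space. The equations bound the second derivatives of $\tilde\varphi,\tilde\vs,\tilde E$ on compact subsets, so $\Psi(\cK)$ is relatively compact.

Along a convergent sequence in $\cK$, the $f_i$ converge locally uniformly and are dominated by a multiple of $w$. Hence $\omega$ converges, as do the initial data in Lemma~\ref{resonant}. So $\tilde y$ and $\tilde\varphi$ converge. The functions $\tilde\vs$ and $\tilde E$ converge by compactness and the uniqueness in Lemma~\ref{coercive}. Thus $\Psi$ is continuous, and it has a fixed point by the Schauder--Tychonoff theorem.

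Consider a fixed point. If $y=y_+$, then $\omega>0$ by \eqref{omega} and Lemma~\ref{root}, so $\tilde y<y$, a contradiction. Similarly $y\ne y_-$. Hence $y$ is an interior point of $[y_-,y_+]$, and $\tilde y=y$ forces $\omega=0$. The fixed point therefore solves \eqref{system}, and in particular is smooth on $(0,1)$. Since the root $y_*$ is simple, \eqref{omega} gives $y=y_*+O(\e^{3/10})$.

By Proposition~\ref{reduction}, $h=e^{2u}g$ is Einstein on $M_0$. It remains to check the hypotheses of Lemma~\ref{extension}, where the constants may depend on $\e$. The bounds on $E$, $DE$, $D\log C_j$ and $Du$ follow from \eqref{K} and Lemma~\ref{terms}(iii). By \eqref{jacobi}, \eqref{system} and $\chi f_i=O(\psi)$, the functions $D^2\varphi$, $D^2\vs$ and $D^2E$ are $O(\chi^{3/4})$. Hence so is $D^2\log C_j$. Differentiating \eqref{theta} and \eqref{J} gives the same bound for $D\theta_j$ and $DJ$, and thus for $D^2u$.
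\end{proof}

\subsection{The volume}

\begin{thm}\label{volume}
The Einstein constant of $h_{p,q}$ is positive, and as $\e\to0$
\[
\frac{\cV(h_{p,q})}{\cV(g_{\rm can})}=(1+o(1))\,\frac{e^3(4\e)^{3/2}}{x_0^{3/2}(1-x_0)^{k/2}} .
\]
\end{thm}

\begin{proof}
Normalize $u(x_0)=0$. By Lemma~\ref{terms}(iii), $Du=O(R\e\psi)$. So $u'=O(Rw)$ and $u=O(R\e|s|)$.

Divide \eqref{lambda} by $A$ and average. By \eqref{lower},
\[
\frac{\Delta u}A=\frac{\cL u}\e+O(R)\,u' .
\]
We have $\av{\cL u}=0$ by \eqref{jacobi}, and $\av w=O(\e)$. So $\av{\Delta u/A}=O(R^2\e)$. Moreover $\Lambda=\mu_1+\mu_2+2+O(Rw)$, and $\av{|e^{2u}-1|}=O(R\e^{3/2})$ by \eqref{moments}. Therefore
\[
\lambda=\mu_1+\mu_2+2+o(1)>0 .
\]
The Einstein constant of $g_{\rm can}$ is $\lambda_{\rm can}=\mu_1+\mu_2-4$, for both fields. Hence $(\lambda/\lambda_{\rm can})^{(N+1)/2}\to e^3$.

Up to a common factor, the volume of either metric is $\av\Phi$, where
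\[
\Phi=e^{(N+1)u}A^{-1/2}\,\Theta_1^{1/2}\Theta_2\;x^{-9/2}(1-x)^{-3k/2}.
\]
In both cases $D\log\Phi=O(R)$. So \eqref{moments} gives $\av\Phi=\Phi(x_0)(1+O(R\sqrt\e))$. At $x_0$, the product $\Theta_1^{1/2}\Theta_2$ equals $(1+o(1))(4\e)^{3/2}$ for $h_{p,q}$, and $x_0^{3/2}(1-x_0)^{k/2}$ for $g_{\rm can}$. The formula follows.
\end{proof}

Since $4\e\sim2/\dim M$, this is the formula of Theorem~\ref{C}.

\subsection{Inhomogeneity and the number of Einstein metrics}
We use the classification of transitive actions on projective spaces \cite{onishchik}; see also \cite{ziller}. For $n\ge2$, a compact connected Lie group acting transitively and almost effectively on $\C P^n$ is locally isomorphic to $SU(n+1)$ or, if $n$ is odd, to $Sp(\frac{n+1}2)$. On $\HH P^n$ it is locally isomorphic to $Sp(n+1)$. In each case the action is equivalent to the standard one.

\begin{thm}\label{inhomogeneous}
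For small $\e$, the identity component $I$ of the isometry group of $h_{p,q}$ has the same orbits as $G$.
\end{thm}

\begin{proof}
An orbit of $I$ is closed, connected and $G$-invariant, so it is the preimage under $x$ of an interval. If this interval is not a point, the orbit has interior points and $I$ is transitive.

Suppose this happens. If $M=\C P^n$, then $G$ has rank $p+q>p+\frac q2=\frac{n+1}2$, which excludes $Sp(\frac{n+1}2)$. The remaining actions are isotropy irreducible. So $h_{p,q}$ is homothetic to $g_{\rm can}$. This contradicts Theorem~\ref{volume}, by which $\cV(h_{p,q})/\cV(g_{\rm can})\to0$.
\end{proof}

This completes the proof of Theorem~\ref{A}.

\begin{thm}\label{counting}
For large $n$, the space $\K P^n$ carries at least $n/5$ pairwise non-homothetic inhomogeneous Einstein metrics. The number of connected components of its Einstein moduli space tends to infinity with $n$.
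\end{thm}

\begin{proof}
Here $d_1+d_2=(k+1)(n+1)$. Take $\eta=\frac1{20}$, and let $p$ run over the integers with
\[
\frac1{20}\le\frac{4p}{(k+1)(n+1)}\le\frac12 .
\]
There are at least $\frac9{40}(n+1)-1$ of them, which exceeds $n/5$ for large $n$. By Theorem~\ref{inhomogeneous}, $4p$ is the smallest codimension of a singular orbit of $I$. So the corresponding metrics are pairwise non-homothetic.

The scalar curvature of unit volume Einstein metrics is locally constant on the moduli space \cite[Cor.~12.52]{besse}, and hence so is $\cV$. Fix an integer $\ell$ and distinct numbers $a_1,\dots,a_\ell\in[\frac14,\frac13]$. For each $i$, choose $p=p_i(n)$ so that $x_0\to a_i$ as $n\to\infty$. The function $a^{-3/2}(1-a)^{-k/2}$ is strictly decreasing on $(0,\frac12]$. By Theorem~\ref{volume}, the $\ell$ metrics so obtained have distinct values of $\cV$ for all large $n$.
\end{proof}

\section{Special cases}\label{s:examples}

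\begin{ex}
Let $\K=\HH$ and $p=q$. Then $x_0=\frac12$ and $\cF(y)=y(36-y^2)$, so $y_*=0$. The weight is constant to leading order. The model metric, with $A=1$ and $C_j=4\e$, is the quotient metric on
\[
\HH P^{2p-1}=\big(S^{8p-1}\times S^3\big)/\big(Sp(1)\times Sp(1)\big),
\]
where the two spheres have radii $1$ and $2\sqrt\e$.
\end{ex}

\begin{ex}
Let $\K=\C$ and $q=2p$. Then $x_0\to\frac12$ as $p\to\infty$, and $\cF$ tends to $-y^3+\frac{76}3y-\frac{64}3$. The root of this cubic in $(-2,2)$ lies between $0.8$ and $0.9$. So the weight is non-constant even though the two singular orbits have the same dimension.
\end{ex}

\begin{remark}
The case $\K=\R$ would correspond to $k=0$ in \eqref{F}. Then $\cF$ vanishes at the extreme weight $y=1/x_0$, and the sign change in Lemma~\ref{root} is lost. The construction therefore depends on the twisting of the $S^3$-bundle over both factors of the base.
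\end{remark}

\appendix
\section{Estimates for the Jacobi operator}\label{s:linear}

Put $\sfd=|\xi|+\sqrt\e$. The function $w$ is locally Lipschitz, with $|Dw|\le w$. All functions $f$ below are continuous on $(0,1)$.

\begin{lemma}\label{first-order}
Let $i\in\{0,2\}$. Suppose that $|f|\le w\sfd^i$ and $\av f=0$. Then $Y=(4\e\chi\sfp)^{-1}\int_0^xf\sfp$ satisfies $|Y|\lesssim w\sfd^{i-1}$.
\end{lemma}

\begin{proof}
As $\av f=0$, we may equally integrate from $1$. So by symmetry it is enough to consider $x\le x_0$. There, put
\[
T\phi=\sfp^{-1}(4\e\chi\sfp\,\phi)'=4\e\chi\phi'+|\xi|\phi .
\]
Since $\sfd'=-1$,
\[
T(w/\sfd)\ge\frac w{\sfd}\Big(|\xi|+\frac{4\e\chi}{\sfd}-4\e\Big)\gtrsim w .
\]
For the last inequality, use the first term if $|\xi|\ge\sqrt\e$, and the second otherwise. Also
\[
T(w\sfd)\ge w\big(|\xi|\sfd-4\e\chi-4\e\sfd\big)\ge w\big(\tfrac12\sfd^2-10\e\big).
\]
Since $\e/\sfd\le\sfd$, a linear combination of $w/\sfd$ and $w\sfd$ gives, for either value of $i$, a function $0\le\phi\lesssim w\sfd^{i-1}$ with $T\phi\ge w\sfd^i$. Integrating $\sfp\,T\phi\ge\sfp|f|$ from $0$ yields $|Y|\le\phi$.
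\end{proof}

\begin{lemma}\label{coercive}
Let $|f|\le w$. In each of the following cases, the equation $\cL v-Wv=f$ has a unique bounded solution on $(0,1)$, and it satisfies the stated estimates.
\begin{enumerate}
\item[(a)] $W=V/\chi$. Then $|v|\lesssim\e\psi$ and $|Dv|\lesssim\e^{1/2}\psi$.
\item[(b)] $W$ is continuous and $W\asymp1$. Then $|v|\lesssim\e^{19/20}$ and $|Dv|\lesssim\e^{9/20}\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $V\ge\chi(x_0)\gtrsim1$ and $-\xi\zeta=V-\chi$. So by \eqref{jacobi}, for fixed $a\in(0,1)$,
\[
\cL\chi^a=\chi^{a-1}\big(a(V-\chi)+O(\e)\big).
\]
In case (a) this gives $(W-\cL)1\gtrsim\chi^{-1}$ and $(W-\cL)\chi^{3/4}\gtrsim\chi^{-1/4}$. By the definition of $w$, suitable multiples of both $\e$ and $\e^{1/4}\chi^{3/4}$ are barriers, and the minimum of these two functions is $\e\psi$.

In case (b), $(W-\cL)(B-\chi^{1/20})\gtrsim\chi^{-19/20}$ for a large constant $B$. Since $w\le(\e/\chi)^{19/20}$, there is a barrier of size $O(\e^{19/20})$.

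Solve the Dirichlet problem with zero data on an exhaustion of $(0,1)$ by compact intervals. The maximum principle and a passage to the limit give a solution with the stated bound on $|v|$.

For any bounded solution, $(4\e\chi\sfp\,v')'=\sfp(f+Wv)$ is integrable. So $\chi\sfp\,v'$ has a limit at each end. These limits vanish, because $v$ is bounded and $1/(\chi\sfp)$ is not integrable at either end. Uniqueness follows by integration by parts. It also follows that Lemma~\ref{first-order}, with $i=0$, applies to $f+Wv$ and that $Y=v'$. Now $f+Wv$ is $O(w)$ in case (a) and $O(\e^{-1/20}w)$ in case (b). As $\sfd\ge\sqrt\e$ and $\chi w=\e\psi$, the bounds on $Dv$ follow.
\end{proof}

\begin{lemma}\label{resonant}
Suppose that $|f|\le w\sfd$ and $\av{\xi f}=0$. Put $Y=(4\e\chi\sfp)^{-1}\int_0^x\xi f\sfp$. Then the solution of $(\cL+1)v=f$ with $v(x_0)=-Y(x_0)$ and $v'(x_0)=0$ satisfies
\[
|v|\lesssim\e\log(1/\e),\qquad |Dv|\lesssim\e\log(1/\e)\,\psi .
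\]
\end{lemma}

\begin{proof}
Both $Y$ and $\xi v'-v$ solve $4\e\chi Z'-\xi Z=\xi f$, and they agree at $x_0$. Hence
\[
\xi v'-v=Y,\qquad 4\e\chi v''=Y+f .
\]
By Lemma~\ref{first-order}, $|Y|\lesssim w\sfd$.

For $|\xi|\le\sqrt\e$, we get $|v''|\lesssim\sqrt\e$. So $|v'|\lesssim\e$ and $|v|\lesssim\e^{3/2}$ there.

For $|\xi|\ge\sqrt\e$, we have $|(v/\xi)'|=|Y|/\xi^2\lesssim w/|\xi|$. The integral of $w/|\xi|$ over this region is $O(\e\log(1/\e))$. Hence $|v/\xi|\lesssim\e\log(1/\e)$, and
\[
|v'|\le|v/\xi|+|Y/\xi|\lesssim w\log(1/\e).
\]
Multiplying by $\chi$ gives the bound on $Dv$.
\end{proof}

\end{document}
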